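\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\Cc}{\mathsf{C}^{\infty}_0}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\bo}{\nabla^{\dagger}\nabla}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\av}{av}
\renewcommand{\Re}{\mathrm{Re}\,}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

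\begin{document}

\title{Ground states and a sharp criterion for the essential
self-adjointness of covariant Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $v$ be a locally square integrable function on a complete Riemannian
manifold such that $|v|$ locally has form bound less than one. We prove that
all semibounded operators $\bo+V$ on vector bundles with locally square
integrable $V\geq v$ are essentially self-adjoint if and only if the scalar
operator $-\Delta+v$ is locally so. For $v\leq0$ we turn this into an explicit
necessary and sufficient condition on the poles of the Newton potential of $v$.
In particular, the usual Kato or Dynkin assumption can be replaced by the form
bound together with pointwise finiteness of that potential. The equivalence
fails for form bound one, and J\"orgens' conjecture turns out to hold on complete
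manifolds precisely in dimensions at most four.
\end{abstract}

\section{Introduction}

By the work of Kato and Simon \cite{Ka,Si}, the operator $-\Delta+V$ is
essentially self-adjoint on $\Cc(\R^m)$ whenever $V\in\LL^2_{\loc}$ and $V^-$
belongs to the Kato class. G\"uneysu and Post \cite[Theorem 1.1]{GP} carried
this over to operators $\bo+V$ on Hermitian vector bundles over arbitrary
complete manifolds. Their theorem and its later extensions have a common
form: a scalar lower bound $v$ for $V$ is required to lie in some class of
functions. These conditions are sufficient but not necessary, which leads to
the problem studied here:
\begin{quote}
\emph{Exactly which scalar lower bounds $V\geq v$ force a semibounded operator
$\bo+V$ to be essentially self-adjoint?}
\end{quote}
The best conceivable answer is that essential self-adjointness of a semibounded
$-\Delta+v$ is enough. For scalar operators in Euclidean space, possibly
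with submanifolds removed, this assertion goes by the name of J\"orgens'
conjecture (cf.\ \cite{Cy,Si2}).

The answer requires some notation. Let $M$ be a smooth connected Riemannian
$m$-manifold without boundary, with distance $\dd(x,y)$ and Laplacian
$-\Delta=\dd^\dagger\dd$. By $(E,\nabla)$ we mean a smooth Hermitian vector
bundle of finite rank over $M$ with a Hermitian covariant derivative. A
\emph{potential} is a measurable, fiberwise self-adjoint section $V=V^+-V^-$ of
$\End(E)$ with $|V|\in\LL^2_{\loc}(M)$. We write $\langle\bullet,\bullet\rangle$
and $\|\bullet\|$ for $\LL^2$ scalar products and norms. Unless stated otherwise,
semiboundedness (from below) and essential self-adjointness refer to the smooth
compactly supported sections. The factor $1/2$ that \cite{GP} puts in front of
$\bo$ is dropped.

A function $v$ is called \emph{locally form small} if for each compact
$K\subset M$ there are $\delta_K<1$ and $C_K$ with
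\begin{equation}\label{small}
\int_K|v||\varphi|^2\,\dd\vol\leq\delta_K\|\dd\varphi\|^2+C_K\|\varphi\|^2
\quad\text{for all }\varphi\in\Cc(M).
\end{equation}
A \emph{ground state} for $v$ on an open set $U$ is an a.e.\ positive
$\psi\in\WW^{1,2}_{\loc}(U)$ with $(-\Delta+v)\psi=0$. Under \eqref{small},
ground states exist near every point and any two are locally comparable
(Section~\ref{proof}). For $v\leq0$ and a small ball $U$ one may think of the
path integral $\psi(x)=\mathbb{E}_x[\exp(-\int_0^{\tau}v(X_s)\,\dd s)]$, where
$X$ is the diffusion generated by $\Delta$ and $\tau$ is its exit time from $U$.
Finally, if $m\geq3$, the set of \emph{poles} of a function $f$ is
\[
\Sigma(f):=\Big\{x\ \Big|\ \int_O\frac{|f(y)|}{\dd(x,y)^{m-2}}\,\vol(\dd y)=\infty
\text{ for all small neighbourhoods $O$ of $x$}\Big\}.
\]

\begin{Theorem}\label{main}
Let $M$ be geodesically complete with $m\geq3$, and let $v\in\LL^2_{\loc}(M)$ be
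real-valued and locally form small. The following are equivalent.
\begin{itemize}
\item[\rm(i)] For every $(E,\nabla)$ and every potential $V\geq v$ such that
$\bo+V$ is semibounded, $\bo+V$ is essentially self-adjoint.
\item[\rm(ii)] For every compact $K\subset M$, the scalar operator
$-\Delta+v^+-1_Kv^-$ is essentially self-adjoint.
\end{itemize}
If $-\Delta+v$ is semibounded, they are also equivalent to:
\begin{itemize}
\item[\rm(ii$'$)] $-\Delta+v$ is essentially self-adjoint.
\end{itemize}
If $v\leq0$, then {\rm(i)} and {\rm(ii)} are also equivalent to:
\begin{itemize}
\item[\rm(iii)] Every point has an open neighbourhood $U$ on which there are a
ground state $\psi$ and an $h\in\LL^2(U)$ with
$\Sigma(v)\cap U\subset\Sigma(h/\psi)$.
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{cor}
In the situation of Theorem~\ref{main}, let $v\leq0$.
\begin{itemize}
\item[\rm(a)] If $\Sigma(v)=\emptyset$, then {\rm(i)} holds.
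\item[\rm(b)] If $\Sigma(v)$ is countable, then {\rm(i)} holds if and only if
for each $x\in\Sigma(v)$ and a ground state $\psi$ near $x$, the function
$\dd(x,\bullet)^{2-m}/\psi$ is not square integrable near $x$.
\end{itemize}
\end{Corollary}

Let us compare these statements with earlier work.

\begin{Remark}
(a) G\"uneysu \cite[Theorem XII.1]{G} enlarged the Kato class of \cite{GP} to the
contractive Dynkin class. Milatovic \cite{Mi} then proved (i) for $v\leq 0$ in the
local contractive Dynkin class; see \cite{GK} for the scalar local Kato case.
With $p$ the heat kernel of $\e^{t\Delta}$, his assumption is that for each
compact $K$ there is a $t>0$ with
\[
\sup_{x\in M}\int_0^t\int_Kp(s,x,y)|v(y)|\,\vol(\dd y)\,\dd s<1 .
\]
Such a $v$ is locally form small \cite{G,Mi}. It has no poles, because
$\int_0^tp(s,x,y)\,\dd s\geq c\,\dd(x,y)^{2-m}$ for $y$ near $x$. So
Corollary~\ref{cor}(a) contains these results for smooth connections. In
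\cite{GP} one takes $v=-|V_2|$, and semiboundedness follows from the global form
bound for Kato functions.

(b) Braverman, Milatovic and Shubin \cite[Theorem 2.13]{BMS} proved (i) for
$v\leq0$ when $\|1_Kv\varphi\|\leq a_K\|\Delta\varphi\|+b_K\|\varphi\|$ with
$a_K<1$ for all compact $K$. This implies \eqref{small} and (ii) by
\cite[Theorems X.18 and X.12]{RS}, so it is covered as well. For $m\leq3$ their
assumption holds for all $v\in\LL^2_{\loc}$; nothing is lost by assuming $m\geq3$.

(c) Already Corollary~\ref{cor}(a) goes beyond both classes. Let $m\geq5$ and
$m(m-4)/4<\beta<(m-2)^2/4$. Take $x_n\in\R^m$ with $|x_n|=2^{-n}$ and put
\[
v(x)=-\sum_n\beta|x-x_n|^{-2}\,1_{\{r_n^2<|x-x_n|<r_n\}} .
\]
If $r_n\to0$ fast enough, then $v\in\LL^2$ and $\Sigma(v)=\emptyset$, and $v$ is
locally form small by Hardy's inequality and a cut-off as in \eqref{model} below.
The Dynkin condition fails, since the Newton potential of $|v|$ at $x_n$ is at least
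$c\log(1/r_n)$. The condition in (b) fails by scaling, since $m(m-4)/4$ is the
sharp Rellich constant.

(d) For $v=-\beta|x|^{-2}$ in $\R^m$, $m\geq5$, with $\beta=\alpha(m-2-\alpha)$
and $0<\alpha<(m-2)/2$, one has $\psi=|x|^{-\alpha}$. Corollary~\ref{cor}(b) gives
the classical threshold $\beta\leq m(m-4)/4$ of Kalf, Walter, Schmincke and Simon
\cite[Section X.4]{RS}, endpoint included.

(e) Hypothesis \eqref{small} is automatic for $m\leq4$, and it is sharp for
$m\geq5$: with $\delta_K=1$, (ii$'$) no longer implies (i). This disproves
J\"orgens' conjecture (Theorem~\ref{joer}). Theorem~\ref{general} gives a less
explicit necessary and sufficient condition that needs neither \eqref{small}
nor completeness.
\end{Remark}

Here is the idea of the proof. Kato's inequality turns a deficiency vector of
$\bo+V$ into a nonnegative \emph{subsolution} of $-\Delta+v$, whereas (ii) only
controls \emph{solutions}. Dually, (ii) approximates a ground state by bounded
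test functions, but a subsolution can only be tested against nonnegative ones.
Truncating the approximants is not continuous in the graph norm. We replace
them by solutions of an obstacle problem in $\LL^2(\psi^2\,\dd\vol)$, whose cost
term is a maximal function of the approximation error. By \eqref{small}, $\psi^2$
is a Muckenhoupt weight. This yields a nondegeneracy estimate which forces the
solutions to vanish wherever $\psi$ is very large.

The estimate is modelled on Caffarelli's nondegeneracy lemma \cite{Ca} and its
version for measurable coefficients \cite{BH}. Condition (iii) is a weighted
analogue of the vanishing of $(2,2)$-capacity in the theory of removable
singularities \cite{AH}. The passage from local regularity to self-adjointness
follows \cite{Sm,Bz,BMS,Mi}.

Section~\ref{proof} contains the proofs of Theorem~\ref{main} and
Corollary~\ref{cor}. Section~\ref{appl} deals with J\"orgens' conjecture. Two
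auxiliary results, obtained by standard methods, are proved in the appendices.

\section{Form small potentials and the proof of Theorem~\ref{main}}\label{proof}

\begin{quote}
\emph{In this section $M$ and $v$ are as in Theorem~\ref{main}.}
\end{quote}
We use three known facts; only the last requires completeness.
\begin{itemize}
\item[(F1)] A symmetric operator $S\geq c>0$ is essentially self-adjoint if and
only if $\ker S^*=\{0\}$ \cite[Theorem X.26]{RS}.
\item[(F2)] If $f$ and $\bo f$ are locally integrable, then
$-\Delta|f|\leq\Re(\bo f,\mathrm{sign}f)$ as distributions
\cite[Theorem 5.7]{BMS}. For smooth $f$ one has $|\dd|f||\leq|\nabla f|$ a.e.
\item[(F3)] If $0\leq f\in\LL^2(M)$ and $(-\Delta+1)f\leq0$, then $f=0$ \cite{PVV}.
\end{itemize}

Most of the work is local. Fix $x_0\in M$ and identify it with $0\in\R^m$ by a
chart. Give $\R^m$ a smooth metric that agrees with that of $M$ on a ball $U$
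about $0$ and is Euclidean outside a compact set. If $U$ is small, Poincar\'e's
inequality and \eqref{small} give $\int|v||\varphi|^2\leq\delta_0\|\dd\varphi\|^2$
on $\Cc(U)$ with $\delta_0<1$. There are $\eta\in\Cc(U)$ with $0\leq\eta\leq1$,
equal to $1$ on some ball $\Omega$ about $0$, for which $\|\dd\eta\|_{\LL^m}$ is
arbitrarily small. For a suitable $\eta$, Sobolev's inequality gives
\begin{equation}\label{model}
\int_\Omega|v||\varphi|^2\leq\delta_0\|\dd(\eta\varphi)\|^2
\leq\delta_0(1+C\|\dd\eta\|_{\LL^m})^2\|\dd\varphi\|^2\leq\delta\|\dd\varphi\|^2
\end{equation}
for all $\varphi\in\Cc(\R^m)$, with $\delta<1$.

Up to and including Proposition~\ref{poles} we work on $\R^m$ with this metric,
and we replace $v$ by $1_\Omega v$. We call this the \emph{model at $x_0$}.
Balls $B_r(x)$ are Euclidean. Constants $c,C>0$ may depend on the model, and
$\asymp$ denotes two-sided bounds with such constants. Let $H\geq0$ be the
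operator of the closed form $q(\varphi)=\|\dd\varphi\|^2+\int v|\varphi|^2$ on
$\WW^{1,2}(\R^m)$. Let $\dot\WW$ be the completion of $\Cc(\R^m)$ in the norm
$\|\dd\varphi\|$.

\begin{Lemma}\label{weight}
There is a unique $\psi\in1+\dot\WW$ with $(-\Delta+v)\psi=0$. It is a.e.\
positive, and $\psi^2$ is a Muckenhoupt $A_2$ weight on $\R^m$. Put
$\dd\mu:=\psi^2\dd\vol$, and let $L$ be the operator in $\LL^2(\mu)$ of the
Dirichlet form
\[
\EE(u)=\int|\dd u|^2\,\dd\mu\quad\text{on}\quad
\WW(\mu):=\{u\in\WW^{1,1}_{\loc}\mid u,|\dd u|\in\LL^2(\mu)\}.
\]
Then $u\mapsto\psi u$ maps $\WW(\mu)$ onto $\WW^{1,2}(\R^m)$, and
$q(\psi u)=\EE(u)$. Thus $H\psi u=\psi Lu$, with $\DD(H)=\psi\,\DD(L)$.
\end{Lemma}

The proof is in Appendix~\ref{appA}. The lemma makes the theory of operators with
$A_2$ weights available. The measure $\mu$ is doubling, and nonnegative local weak
solutions of $Lu=0$ satisfy Harnack's inequality \cite{FKS}. Moreover
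$\e^{-tL}1=1$, and the kernel of $\e^{-tL}$ with respect to $\mu$ satisfies
\begin{equation}\label{gauss}
0\leq \e^{-tL}(x,y)\leq\frac{C}{\mu(B_{\sqrt t}(x))}\,\e^{-c|x-y|^2/t},\qquad t>0;
\end{equation}
see \cite{CR}, or combine the Poincar\'e inequality of \cite{FKS} with \cite{St}.
If $\psi'$ is a ground state on an open subset of $\Omega$, then $\psi'/\psi$ is a
positive local weak solution of $Lu=0$ by Lemma~\ref{weight}. Hence
$\psi'\asymp\psi$ locally.

For $0\leq k\in\LL^2(\mu)$ and $r_j:=2^{-j}$ we set
\[
\av_Bk:=\frac1{\mu(B)}\int_Bk\,\dd\mu,\qquad
\MM k(x):=\sup_{B\ni x}\av_Bk,\qquad
Pk(x):=\sum_{j\geq0}r_j^2\av_{B_{r_j}(x)}k ,
\]
the supremum being over balls. The operator $\MM$ is bounded in $\LL^2(\mu)$, and
$Pk$ is lower semicontinuous. Summing \eqref{gauss} over dyadic annuli gives
\[
\int\e^{-tL}(x,y)|x-y|\,\mu(\dd y)\leq C\sqrt t,\qquad
\e^{-tL}k(x)\leq C\inf_{B_{\sqrt t}(x)}\MM k .
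\]
Integrating in $t$ we obtain, for $\lambda>0$ and compactly supported Lipschitz
functions $\zeta$,
\begin{align}
\|\lambda(L+\lambda)^{-1}\zeta-\zeta\|_\infty&\leq C\lambda^{-1/2}\,\mathrm{Lip}(\zeta),
\label{res1}\\
(L+1)^{-1}k&\leq C\,P(\MM k)\quad\text{a.e.}\label{res2}
\end{align}

All the conditions in Theorem~\ref{main} will be compared with the following one.
\begin{itemize}
\item[(C)] \emph{There are a ball $\Omega'\Subset\Omega$ about $0$ and a function
$0\leq k\in\LL^2(\mu)$ such that $\psi$ is essentially bounded on
$\Omega'\cap\{Pk\leq t\}$ for every $t<\infty$.}
\end{itemize}

\begin{Proposition}\label{nec}
Suppose that some real $\tilde v\in\LL^2_{\loc}(M)$ equals $v$ on $\Omega$ and
that $-\Delta+\tilde v$ is essentially self-adjoint on $\Cc(M)$. Then {\rm(C)} holds.
\end{Proposition}

\begin{proof}
Take a ball $\Omega'\Subset\Omega$ about $0$ and $\chi\in\Cc(\Omega)$ with
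$\chi=1$ on $\Omega'$. We have
$(-\Delta+\tilde v)(\chi\psi)=-2(\dd\chi,\dd\psi)-\psi\Delta\chi\in\LL^2$. So there
are $\varphi_n\in\Cc(M)$ that converge to $\chi\psi$ in the graph norm. For real
$\eta\in\Cc(\Omega)$ and $\varphi\in\Cc(M)$,
\[
(1-\delta)\|\dd(\eta\varphi)\|^2\leq q(\eta\varphi)
=\Re\langle(-\Delta+\tilde v)\varphi,\eta^2\varphi\rangle+\|\varphi\,\dd\eta\|^2 .
\]
Hence the convergence also holds in $\WW^{1,2}_{\loc}(\Omega)$. After multiplying
by a cut-off function equal to $1$ near $\supp\chi$ and passing to a subsequence,
we may assume that $\varphi_n\in\Cc(\Omega)$ and that
$g_n:=(H+1)(\chi\psi-\varphi_n)$ satisfies $\|g_n\|\leq2^{-n}$.

Put $k_n:=\MM(|g_n|/\psi)$ and $k:=\sum_nk_n\in\LL^2(\mu)$. By \eqref{res2}, a.e.\
on $\Omega'\cap\{\psi>2\|\varphi_n\|_\infty\}$ we have
\[
\tfrac12\leq|\chi-\varphi_n/\psi|=|(L+1)^{-1}(g_n/\psi)|\leq C\,Pk_n .
\]
Thus $Pk\geq N/(2C)$ a.e.\ on
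$\Omega'\cap\{\psi>2\max_{n\leq N}\|\varphi_n\|_\infty\}$ for every $N$, which is (C).
\end{proof}

The next proposition supplies the nonnegative test functions.

\begin{Proposition}\label{obst}
Let $0\leq k\in\LL^2(\mu)$, $\eps>0$, and $\gamma\in\Cc(\R^m)$ with
$0\leq\gamma\leq1$. Then there is a $u\in\DD(L)$ with
\[
0\leq u\leq1,\qquad|(L+1)u-\gamma|\leq\eps\MM k,\qquad
\supp u\subset\{Pk\leq C/\eps\}.
\]
\end{Proposition}

\begin{proof}
Let $u$ be the minimiser, among the real elements of $\WW(\mu)$, of the
continuous, coercive and strictly convex functional
\[
J(u)=\tfrac12\EE(u)+\int\big(\tfrac12u^2+\eps u^+\MM k-\gamma u\big)\,\dd\mu .
\]
Since $J(u^+)\leq J(u)$, we have $u\geq0$. The one-sided derivative of $J$ in a
real direction $\xi\in\WW(\mu)$ is nonnegative, that is,
\[
\int(\gamma-u)\xi\,\dd\mu-\EE(u,\xi)\leq
\eps\int_{\{u>0\}}\xi\,\MM k\,\dd\mu+\eps\int_{\{u=0\}}\xi^+\MM k\,\dd\mu .
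\]
Applying this to $\pm\xi$ shows that $u\in\DD(L)$ and
\begin{equation}\label{EL}
(L+1)u=\gamma-\eps\theta\,\MM k,\qquad0\leq\theta\leq1,\qquad
\theta=1\text{ on }\{u>0\}.
\end{equation}
In particular $u\leq(L+1)^{-1}\gamma\leq1$.

Fix $x\in\supp u$. Write $B_r=B_r(x)$, and let $A(r)>0$ be the essential supremum
of $u$ on $B_r$. We claim that, for real $\kappa$,
\begin{equation}\label{nondeg}
Lu\leq-\kappa\ \text{ on }B_r\cap\{u>0\}\quad\Longrightarrow\quad
A(r/2)\leq A(r)-c\kappa r^2 .
\end{equation}
By \eqref{EL}, the premise holds with $\kappa=\eps\av_{B_r}k-1$. Summing
\eqref{nondeg} over $r=r_j$ then gives $\eps Pk(x)\leq1/c+4/3$, as required.

It remains to prove \eqref{nondeg}, and we may assume $\kappa>0$. We first show
that there is a $c_1>0$, depending only on the model, such that for
$0<s<\rho\leq r$,
\begin{equation}\label{step}
u\leq A\text{ on }B_\rho,\quad0\leq a\leq\min(A,c_1\kappa s^2)
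\quad\Longrightarrow\quad u\leq A-a/2\text{ on }B_{\rho-s}.
\end{equation}
Let $0\leq\zeta_0\leq1$ be $2/s$-Lipschitz, equal to $1$ on $B_{\rho-s}$ and to
$0$ outside $B_{\rho-s/2}$. Put $\lambda:=4/(c_1s^2)$ and
$\zeta:=\lambda(L+\lambda)^{-1}\zeta_0$. If $c_1$ is small, \eqref{res1} gives
\[
0\leq\zeta\leq1,\qquad|\zeta-\zeta_0|\leq\tfrac14,\qquad
aL\zeta=a\lambda(\zeta_0-\zeta)\leq\kappa .
\]
The function $\xi:=1_{B_\rho}(u+a\zeta-A-a/4)^+$ vanishes outside $B_{\rho-s/2}$,
so it belongs to $\WW(\mu)$. Where $\xi>0$ we have $u>A-3a/4\geq0$. Therefore
\[
\EE(\xi)=\EE(u+a\zeta,\xi)=\int(Lu+aL\zeta)\,\xi\,\dd\mu\leq0 ,
\]
and $\xi=0$. As $\zeta\geq3/4$ on $B_{\rho-s}$, this proves \eqref{step}.

Suppose that $A(r)\leq c_1\kappa r^2/64$. Starting from $\rho=r$, apply
\eqref{step} successively with $a=A=2^{-i}A(r)$ and
$s=s_i:=(2^{-i}A(r)/(c_1\kappa))^{1/2}$ for $i=0,1,\dots$. Since
$\sum_is_i<r/2$, we get $A(r/2)=0$, contrary to $x\in\supp u$. Hence
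$A(r)>c_1\kappa r^2/64$. Now \eqref{step} with $\rho=r$, $s=r/2$, $A=A(r)$ and
$a=c_1\kappa r^2/64$ gives \eqref{nondeg} with $c=c_1/128$.
\end{proof}

\begin{Proposition}\label{reg}
Assume {\rm(C)}. If $0\leq f\in\LL^2_{\loc}(\Omega')$ satisfies
$(-\Delta+v)f\leq0$ as a distribution in $\Omega'$, then
$|v|f^2\in\LL^1_{\loc}(\Omega')$.
\end{Proposition}

\begin{proof}
Fix $0\leq\chi\in\Cc(\Omega')$. By the Riesz theorem there is a real
$F\in\WW^{1,2}(\R^m)$ such that, for all real $\varphi\in\WW^{1,2}(\R^m)$,
\[
q(F,\varphi)+\langle F,\varphi\rangle=
\int f\big(\chi\varphi+2(\dd\chi,\dd\varphi)+\varphi\Delta\chi\big)\,\dd\vol .
\]
Take $k$ from (C), let $\gamma,\eps,u$ be as in Proposition~\ref{obst}, and put
$\varphi_\eps:=\psi u\in\DD(H)$. Then $\varphi_\eps\geq0$. By (C) and the
inclusion for $\supp u$, it is essentially bounded on $\Omega'$. So
$-\Delta\varphi_\eps=H\varphi_\eps-v\varphi_\eps\in\LL^2(\Omega')$, and elliptic
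regularity gives $\chi\varphi_\eps\in\WW^{2,2}\cap\LL^\infty$.

The mollifications of $\chi\varphi_\eps$ are nonnegative, and they converge in
$\WW^{2,2}$ as well as boundedly a.e. Since $vf\in\LL^1_{\loc}$, it follows that
$\int f(-\Delta+v)(\chi\varphi_\eps)\,\dd\vol\leq0$. By the definition of $F$ this
reads
\[
\langle\chi f-F,(H+1)\varphi_\eps\rangle\leq0 .
\]
As $\eps\to0$, we have $(H+1)\varphi_\eps=\psi(L+1)u\to\psi\gamma$ in $\LL^2$.
Since $\gamma$ is arbitrary and $\psi>0$, we conclude that $0\leq\chi f\leq F$.
Finally, $|v|F^2\in\LL^1$ by \eqref{model}.
\end{proof}

To make (C) explicit we need the following theorem of Frazier, Nazarov and
Verbitsky \cite{FNV}.

\begin{Theorem}\label{fnv}
Let $\omega$ be a $\sigma$-finite measure and $K$ a symmetric kernel with values
in $(0,\infty]$ such that $1/K$ satisfies the triangle inequality up to a constant
factor. Suppose that the integral operator with kernel $K$ has norm less than $1$
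in $\LL^2(\omega)$, and let $K_1=K,K_2,\dots$ be its iterated kernels. Then there
is a $C$ such that $\sum_{j\geq1}K_j\leq K\exp(CK_2/K)$ pointwise.
\end{Theorem}

\begin{Proposition}\label{poles}
Let $v\leq0$. Then {\rm(C)} holds if and only if $x_0$ has a neighbourhood as in
{\rm(iii)}.
\end{Proposition}

\begin{proof}
Let $w:=-v$. The Green function of the model satisfies
$G(x,y)\asymp|x-y|^{2-m}$ \cite{LSW}. Put $Tf:=\int G(\bullet,y)f(y)w(y)\vol(\dd y)$.
By \eqref{model}, $T$ has norm at most $\delta$ in both $\dot\WW$ and
$\LL^2(w\,\dd\vol)$, and $T1\in\dot\WW$. Hence $\psi=\sum_{j\geq0}T^j1$. We use
this everywhere defined, lower semicontinuous version, for which
$\psi=1+T\psi\geq1$.

Apply Theorem~\ref{fnv} with $K=G$ and $\dd\omega=w\,\dd\vol$, and fix the second
variable at a point $y\notin\overline\Omega$. Since $G(\bullet,y)\asymp1$ on
$\Omega$, we have $K_j(\bullet,y)\asymp T^{j-1}1$ there, uniformly in $j$. Thus
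$T1\leq\psi\leq C\exp(C\,T1)$ on $\Omega$, and
\begin{equation}\label{pole}
\Sigma(v)\cap\Omega=\{\psi=\infty\}\cap\Omega .
\end{equation}

Next consider the continuous functions
\[
\Psi_r(x):=1+\int\max(r,|x-y|)^{2-m}w(y)\psi(y)\,\dd y .
\]
As $r\downarrow0$ they increase to a function $\Psi_0\asymp\psi$. From
$\psi=1+T\psi$ we see that $\psi\geq c\Psi_r(x)$ on $B_r(x)$, and that the Lebesgue
mean of $\psi$ over $B_r(x)$ is at most $C\Psi_r(x)$. By the $A_2$ property and
Jensen's inequality, the mean of $\psi^2$ is at most a constant times the squared
mean of $\psi$. Consequently
\begin{equation}\label{A1}
\mu(B_r(x))\leq Cr^m\Psi_r(x)^2\leq Cr^m\inf_{B_r(x)}\psi^2 .
\end{equation}
Decomposing $B_1(x)$ dyadically, we obtain for $0\leq k\in\LL^2(\mu)$
\begin{equation}\label{newton}
c\int_{B_1(x)}\frac{k(y)\,\dd y}{|x-y|^{m-2}}\leq Pk(x)\leq
C\int_{B_1(x)}\frac{\MM k(y)\,\dd y}{|x-y|^{m-2}} .
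\end{equation}
The first inequality uses \eqref{A1}, and the second uses
$\av_Bk\leq\inf_B\MM k$.

Assume (C), and let $x\in\Sigma(v)\cap\Omega'$. By \eqref{pole} and lower
semicontinuity of $\psi$, for each $t$ we have $Pk>t$ a.e.\ near $x$. Let $N$ be
the Euclidean Newton potential of the restriction of $\MM k$ to the
$1$-neighbourhood of $\Omega'$. Then $CN\geq Pk$ on $\Omega'$ by \eqref{newton}.
Since $N$ is superharmonic, $N(x)=\infty$. As $\MM k$ is locally integrable, this
means $x\in\Sigma(\MM k)$. So $U=\Omega'$ and $h=\psi\,\MM k$ are as in (iii).

Conversely, let $U$ and $h$ be as in (iii). After shrinking $U$ we may assume that
$U\subset\Omega$ and, by comparability, that the ground state is $\psi$. Extend $h$
by zero, and take a ball $\Omega'\Subset U$ about $0$. The function $a:=w/\psi$
lies in $\LL^2(\mu)$, because $w\in\LL^2$. Choose $t_n\uparrow\infty$ with
$\|a1_{\{a>t_n\}}\|_{\LL^2(\mu)}\leq2^{-n}$ and put
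\[
k:=|h|/\psi+\sum_{n\geq1}a1_{\{a>t_n\}}\in\LL^2(\mu).
\]
Then $a\leq t_n+k/n$ for all $n$. For $t<\infty$ the set
$Z:=\overline{\Omega'}\cap\{Pk\leq t\}$ is compact. By \eqref{newton} it does not
meet $\Sigma(h/\psi)$, so $\Psi_0<\infty$ on $Z$ by \eqref{pole}. Now \eqref{A1}
gives
\[
\Psi_{r_{j+1}}(x)-\Psi_{r_j}(x)\leq Cr_j^{2-m}\int_{B_{r_j}(x)}a\,\dd\mu
\leq C\,\Psi_{r_j}(x)^2\,r_j^2\av_{B_{r_j}(x)}a .
\]
Divide by $\Psi_{r_j}\Psi_{r_{j+1}}\geq\Psi_{r_j}^2$ and sum over $j\geq i$. On
$Z$ this yields, for all $n$,
\[
0\leq1/\Psi_{r_i}-1/\Psi_0\leq C\,(r_i^2t_n+t/n).
\]
So $1/\Psi_0$ is a uniform limit of continuous functions on $Z$. It is positive
there, hence bounded away from zero. Thus $\psi$ is bounded on $Z$.
\end{proof}

We now return to $M$ and assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a model at each point of $M$. The operators in (ii) are semibounded by
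\eqref{small}, and their potentials are $\geq v$. So (i) implies (ii), and it
implies (ii$'$) if $-\Delta+v$ is semibounded. By Proposition~\ref{nec}, each of
(ii) and (ii$'$) implies (C) at every point. For $v\leq0$ the latter is equivalent
to (iii) by Proposition~\ref{poles}. It remains to deduce (i) from (C) at every
point.

Let $V$ be as in (i). Adding a nonnegative constant to $V$, we may assume
$\bo+V\geq1$. Let $f$ be a square integrable section with $(\bo+V)f=0$. By (F1) we
must show $f=0$, which takes three steps.

\medskip
(I) \emph{One has $|v||f|^2\in\LL^1_{\loc}(M)$.}

Since $\bo f=-Vf$ is locally integrable, (F2) gives $(-\Delta+v)|f|\leq0$. Now
apply Proposition~\ref{reg} at each point.

\medskip
(II) \emph{Let $\mathsf Q$ be the closure of $\Gamma_{\Cc}(M,E)$ in the norm given
by $\|\xi\|_{\mathsf Q}^2=\|\nabla\xi\|^2+\langle(V^++1)\xi,\xi\rangle$. Then
$\chi f\in\mathsf Q$ for all real $\chi\in\Cc(M)$.}

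We have $|V^-|\leq|v|$. By \eqref{small} and (F2), for each compact $K$,
\begin{equation}\label{Q}
\int_K|v||\xi|^2\,\dd\vol\leq(1+C_K)\|\xi\|_{\mathsf Q}^2 .
\end{equation}
For $\xi\in\Gamma_{\Cc}(M,E)$, testing the equation for $f$ with $\chi\xi$ gives
\[
\langle\chi f,(\bo+V^++1)\xi\rangle=
\big\langle f,\chi(V^-+1)\xi+2\nabla_{\mathrm{grad}\chi}\xi+(\Delta\chi)\xi\big\rangle .
\]
By (I) and \eqref{Q}, the right-hand side is bounded by a multiple of
$\|\xi\|_{\mathsf Q}$. Let $f'\in\mathsf Q$ represent this functional. Then
$(\bo+V^++1)(\chi f-f')=0$, so $(-\Delta+1)|\chi f-f'|\leq0$ by (F2). By (F3),
$\chi f=f'$.

\medskip
(III) \emph{One has $f=0$.}

Let $\mathfrak t(\xi,\xi'):=\int\big((\nabla\xi,\nabla\xi')+(V\xi,\xi')\big)\dd\vol$.
By (II), $\chi f$ and $\chi^2f$ are limits in $\mathsf Q$ of smooth sections
supported in one compact set. Using \eqref{Q} we get
$\mathfrak t(f,\chi^2f)=0$ and
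\[
\|\chi f\|^2\leq\mathfrak t(\chi f,\chi f)
=\Re\mathfrak t(f,\chi^2f)+\|\dd\chi\otimes f\|^2\leq\|\dd\chi\|_\infty^2\|f\|^2 .
\]
By completeness we can let $\chi\to1$ pointwise with $\|\dd\chi\|_\infty\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (a), take $h=0$ in (iii). For (b), put $g_x:=\dd(x,\bullet)^{2-m}/\psi$. If
$g_x$ is square integrable near some $x\in\Sigma(v)$, then
$x\notin\Sigma(h/\psi)$ for all $h\in\LL^2$, and (iii) fails. Otherwise take
$U=\Omega$ and $\psi\geq1$ from a model, and enumerate $\Sigma(v)\cap U$ as
$(x_n)$. Since $g_{x_n}\notin\LL^2(U)$, there are $h_n\geq0$ with $\|h_n\|\leq1$
and $\int_Uh_ng_{x_n}=\infty$. As $g_{x_n}$ is bounded away from $x_n$, we have
$x_n\in\Sigma(h_n/\psi)$. So (iii) holds with $h=\sum_n2^{-n}h_n$.
\end{proof}

\section{Application to J\"orgens' conjecture}\label{appl}

We now ask what remains true without \eqref{small}.

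\begin{Theorem}\label{joer}
{\rm(a)} Let $M$ be geodesically complete with $m\leq4$. Let $v\in\LL^2_{\loc}(M)$
be real, with $-\Delta+v$ semibounded and essentially self-adjoint. Then $\bo+V$
is essentially self-adjoint for all $(E,\nabla)$ and all potentials $V\geq v$.

{\rm(b)} For each $m\geq5$ there are functions $v\leq V\leq0$ in
$\LL^2_{\loc}(\R^m)$, smooth away from $0$, such that $-\Delta+v\geq-1/2$ and
$-\Delta+v$ is essentially self-adjoint, whereas $-\Delta+V$ is not. This holds on
$\Cc(\R^m)$ as well as on $\Cc(\R^m\setminus\{0\})$.
\end{Theorem}

The function $v$ in (b) satisfies \eqref{small} with $\delta_K=1$ and $C_K=1/2$.
It will be obtained from an inverse square potential by adding narrow wells that
accumulate at the origin. Let $m\geq5$, write $X:=\R^m\setminus\{0\}$, and put
\[
\alpha:=\frac{m-2}2-\frac9{10}>0,\qquad V(x):=-\frac{\alpha(m-2-\alpha)}{|x|^2}.
\]
Let $S$ be the Friedrichs realization of $-\Delta+V$. By Hardy's inequality its
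form domain is $\WW^{1,2}(\R^m)$, and $S\geq c(-\Delta)$ as forms. Let $\DD_0$ be
the closure of $\Cc(X)$ in $\DD(S)$.

Separation of variables leads to the operators
$-\dd^2/\dd r^2+(\nu_l^2-\frac14)r^{-2}$ with $\nu_l^2=(9/10)^2+l(l+m-2)$. Only
$l=0$ is in the limit circle case at $0$ \cite[Appendix to X.1]{RS}. So the
orthogonal complement of the closed space $(S+1)\DD_0$ is spanned by
\[
\phi(x):=|x|^{1-m/2}K_{9/10}(|x|)>0,\qquad
\phi(x)\sim c|x|^{-(m-2-\alpha)}\text{ as }x\to0,
\]
where $K_{9/10}$ is the modified Bessel function. In other words,
\[
\DD_0=\ker\ell,\qquad\text{where }\ \ell(\varphi):=\int\phi\,(S+1)\varphi\,\dd x .
\]
Apply Green's formula on $\{|x|>r\}$. For $\varphi\in\Cc(\R^m)$ the boundary term
is $O(r^\alpha)$, so $\ell(\varphi)=0$. By (F1), $-\Delta+V$ is therefore not
essentially self-adjoint on $\Cc(\R^m)$ or on $\Cc(X)$. Next let
$\varphi_*:=\chi|x|^{-\alpha}\in\DD(S)$, where $\chi\in\Cc(\R^m)$ equals $1$ near
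$0$. For this function the boundary term tends to a nonzero multiple of
$m-2-2\alpha\neq0$. Hence $\mathbb C\varphi_*+\Cc(X)$ is a core for $S$.

\begin{Lemma}\label{well}
Let $0\leq Q\in\Cc(X)$ with $\inf\sigma(S-Q)>-1/2$, let $g\in\LL^2(\R^m)$, and let
$\eps>0$. Then there are $0\leq W\in\Cc(X\cap B_\eps(0))$ and $\varphi\in\Cc(X)$ with
\[
\|W\|<\eps,\qquad\inf\sigma(S-Q-W)>-1/2,\qquad\|(S-Q-W+1)\varphi-g\|<\eps .
\]
\end{Lemma}

\begin{proof}
Choose $\lambda\in(0,1/2)$ with $\inf\sigma(S-Q)>-\lambda$. The form of
$S-Q+\lambda$ then dominates $c\|\bullet\|^2_{\WW^{1,2}}$. Choose also
$\varphi'\in\mathbb C\varphi_*+\Cc(X)$ with $\|(S-Q+1)\varphi'-g\|<\eps/2$.

Let $R>0$ be small, let $|z|=R$, and put $\rho:=R^{(m-1)/(m-2)}$. The constants
below do not depend on $R$. Fix $0\leq\zeta\in\Cc(B_1(0))$ with $\zeta=1$ on
$B_{1/2}(0)$, and put $W:=t\zeta((\bullet-z)/\rho)$. The bottom of the spectrum of
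$S-Q-W$ is continuous in $t\geq0$, and it is at most $C\rho^{-2}-t$. So it equals
$-\lambda$ for some $0<t\leq C\rho^{-2}$, which we fix. As
$|\varphi'|\leq C|x|^{-\alpha}$,
\begin{equation}\label{w1}
\|W\|+\|W\varphi'\|\leq C\rho^{(m-4)/2}R^{-\alpha}
=CR^{\frac9{10}-\frac m{2(m-2)}}\leq CR^{1/15}.
\end{equation}

Since $Q+W$ is $S$-compact, $-\lambda$ is an eigenvalue of $S-Q-W$, with an
eigenfunction $u\geq0$. The number $s:=\int Wu\,\dd x$ is positive, because
$-\lambda\notin\sigma(S-Q)$. On $B_{2\rho}(z)$ we have $|\Delta u|\leq C\rho^{-2}u$.
The inequalities of Harnack and Sobolev therefore give
$\sup_{B_\rho(z)}u\leq C\rho^{-(m-2)/2}\|u\|_{\WW^{1,2}}$, whence
\[
c\|u\|_{\WW^{1,2}}^2\leq\int Wu^2\,\dd x\leq Cs\,R^{-(m-1)/2}\|u\|_{\WW^{1,2}} .
\]
On the other hand,
\[
\ell(u)=\int\phi\,(Q+W+1-\lambda)u\,\dd x\geq s\inf_{B_\rho(z)}\phi
\geq cs\,R^{-(m-1)/2-2/5}.
\]
Together these give
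\begin{equation}\label{w2}
\|u\|/\ell(u)\leq CR^{2/5}.
\end{equation}
The function $\varphi'':=\varphi'-\ell(\varphi')u/\ell(u)$ lies in $\DD_0$, and
\[
(S-Q-W+1)\varphi''=(S-Q+1)\varphi'-W\varphi'-(1-\lambda)\ell(\varphi')\,u/\ell(u).
\]
By \eqref{w1} and \eqref{w2}, for small $R$ this has distance less than $\eps$
from $g$. It remains to approximate $\varphi''$ in $\DD(S)$ by some
$\varphi\in\Cc(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{joer}]
(a) The operator $\bo+V$ is semibounded by (F2). For $m\leq3$ the claim is
contained in \cite[Theorem 2.13]{BMS}. For $m=4$ we have
$v\in\LL^{m/2}_{\loc}$, so $v$ is locally form small by Sobolev's inequality, and
Theorem~\ref{main} applies.

(b) Let $(g_n)$ be dense in $\LL^2(\R^m)$. Construct $W_n$ and $\varphi_n$
inductively from Lemma~\ref{well}, with $Q=W_1+\dots+W_{n-1}$ and $g=g_n$. At the
$n$-th stage take $\eps\leq2^{-n}$ so small that $B_\eps(0)$ misses the supports of
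$\varphi_1,\dots,\varphi_{n-1}$. Then $v:=V-\sum_nW_n$ lies in $\LL^2_{\loc}(\R^m)$
and is smooth on $X$. By monotone convergence, $-\Delta+v\geq-1/2$ on $\Cc(\R^m)$.
Since $W_j\varphi_n=0$ for $j>n$, we have
$\|(-\Delta+v+1)\varphi_n-g_n\|<2^{-n}$. So $(-\Delta+v+1)\Cc(X)$ is dense, and (F1)
finishes the proof.
\end{proof}

Thus in general the scalar operator does not decide the matter. What does decide
it is the Liouville property on which Kato's method \cite{Ka} rests. Its
sufficiency is classical; the point of the next theorem is its necessity.

\begin{Theorem}\label{general}
Let $M$ be of any dimension and not necessarily complete. Let
$v\in\LL^2_{\loc}(M)$ be real with $-\Delta+v\geq1$ on $\Cc(M)$. The following are
equivalent.
\begin{itemize}
\item[\rm(a)] $\bo+V$ is essentially self-adjoint for all $(E,\nabla)$ and all
potentials $V\geq v$.
\item[\rm(b)] $-\Delta+V$ is essentially self-adjoint for all scalar potentials
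$V\geq v$.
\item[\rm(c)] If $0\leq f\in\LL^2(M)$ and $(-\Delta+v)f\leq0$, then $f=0$.
\end{itemize}
\end{Theorem}

\begin{proof}
(F1) and (F2) show that (c) implies (a), and (b) is a special case of (a).

Suppose that some $f\neq0$ violates (c). Then $\nu:=(\Delta-v)f$ is a nonnegative
Radon measure. Take a locally finite cover of $M$ by relatively compact smooth
coordinate balls $U_j$, and a partition of unity $\chi_j\in\Cc(U_j)$. The measure
$\nu_j:=\chi_j\nu$ is the sum of $\chi_j\Delta f\in\WW^{-2,2}$ and
$-\chi_jvf\in\LL^1$. With $a_j:=4^j\nu_j(M)+1$, Lemma~\ref{semi} yields $u_j\geq0$
such that
\[
-\Delta u_j+(v^++1)u_j+a_ju_j^2=\nu_j,\qquad\|u_j\|\leq2^{-j}.
\]
By the last assertion of that lemma, on a given compact set all but finitely many
of the functions $a_ju_j$ have a common bound. Hence
$s:=\sup_ja_ju_j\in\LL^2_{\loc}(M)$. Put $u:=\sum_ju_j\in\LL^2(M)$ and
\[
W:=\frac{(v^-+1)u+\sum_ja_ju_j^2}{f+u},
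\]
with $W:=0$ where $f+u=0$. Since $\sum_ja_ju_j^2\leq su$, we have
$0\leq W\leq v^-+1+s$, so $W\in\LL^2_{\loc}(M)$. Adding up the equations gives
$(-\Delta+v+W)(f+u)=0$. As $0\neq f+u\in\LL^2(M)$, (b) fails for $V=v+W$.
\end{proof}

\begin{Remark}
(a) For $v=1$, condition (c) is equivalent to the $\LL^2$-positivity preserving
property of $M$. So this property holds if and only if all operators $-\Delta+V$
with $0\leq V\in\LL^2_{\loc}(M)$ are essentially self-adjoint. This is the converse
of implication (1) in \cite[Theorem 1.1]{BLV}.

(b) Theorem~\ref{joer}(a) uses completeness. We make no claim about J\"orgens'
question for $\R^m$, $m\leq4$, with submanifolds removed.
\end{Remark}

\appendix
\section{Ground states as Muckenhoupt weights}\label{appA}

The argument below follows Moser's proof of Harnack's inequality.

\begin{proof}[Proof of Lemma~\ref{weight}]
By \eqref{model}, $q$ is bounded and coercive on $\dot\WW$, and
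$|\int v\varphi|\leq\|v\|_{\LL^1}^{1/2}\|\dd\varphi\|$. So $\psi$ exists, is real
and is unique. Testing the equation with $\psi^-\in\dot\WW$ gives $\psi\geq0$.
Also $\psi\not\equiv0$, since $\dot\WW\subset\LL^{2m/(m-2)}$.

For $\eps>0$, the function $\psi_\eps:=\psi+\eps$ solves
$(-\Delta+v_\eps)\psi_\eps=0$ with $|v_\eps|=|v|\psi/\psi_\eps\leq|v|$. So both
$z=\psi_\eps$ and $z=1/\psi_\eps$ lie in $\WW^{1,2}_{\loc}$ and satisfy
$-\Delta z\leq|v|z$ weakly. For real $\eta\in\Cc(\R^m)$, test this inequality with
$\eta^2z$, and test the equation for $\psi_\eps$ with $\eta^2/\psi_\eps$. With
\eqref{model} we get
\begin{equation}\label{cacc}
(1-\delta)\|\dd(\eta z)\|^2\leq\|z\,\dd\eta\|^2,\qquad
\|\eta\,\dd\log\psi_\eps\|^2\leq6\|\dd\eta\|^2 .
\end{equation}
Write $[f]_B$ for the Lebesgue mean over a ball $B$. The first estimate and
Sobolev's inequality give a reverse H\"older inequality between the exponents
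$2m/(m-2)$ and $2$ on concentric balls. Its usual self-improvement
\cite[Chapter 3]{HKM} gives $[z^2]_B^{1/2}\leq C_s[z^s]_{2B}^{1/s}$ for every
$s>0$. The second estimate and Poincar\'e's inequality bound $\log\psi_\eps$ in
$\mathsf{BMO}(\R^m)$. By the John--Nirenberg theorem,
$[\psi_\eps^s]_{2B}[\psi_\eps^{-s}]_{2B}\leq C$ for some $s>0$. Hence
\[
[\psi_\eps^2]_B\,[\psi_\eps^{-2}]_B\leq C ,
\]
uniformly in $B$ and $\eps$. Let $\eps\to0$. Large balls show that
$\psi^{-2}\in\LL^1_{\loc}$, so $\psi>0$ a.e. The limiting inequality is the $A_2$
condition for $\psi^2$.

For $A_2$ weights, $\WW(\mu)$ is a Hilbert space in which $\Cc(\R^m)$ is dense
\cite{Ki}. For $u\in\Cc(\R^m)$, testing the equation for $\psi$ with $\psi|u|^2$
gives $q(\psi u)=\EE(u)$. So multiplication by $\psi$ maps $\WW(\mu)$ isometrically
onto a closed subspace of $\WW^{1,2}(\R^m)$, normed by $(q+\|\bullet\|^2)^{1/2}$.
For $\varphi\in\Cc(\R^m)$, the functions $\varphi/\psi_\eps$ are bounded in
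$\WW(\mu)$ by \eqref{cacc}, and they converge to $\varphi/\psi$ in $\LL^2(\mu)$.
Thus $\varphi/\psi\in\WW(\mu)$, and the map is onto.
\end{proof}

\section{A semilinear equation with measure data}

The following is a variant of the existence theorem of Baras and Pierre \cite{BP},
combined with the Keller--Osserman bound. Here $M$ need not be complete.

\begin{Lemma}\label{semi}
Let $U\Subset M$ be a smooth coordinate ball, let $1\leq b\in\LL^2_{\loc}(M)$, and
let $a>0$. Let $\nu=\tau+g$ be a nonnegative measure, where $\tau\in\WW^{-2,2}$ and
$g\in\LL^1$ are real and compactly supported in $U$. Then there is a
$0\leq u\in\LL^2(M)$ with
\[
-\Delta u+bu+au^2=\nu,\qquad a\|u\|^2\leq\nu(M).
\]
Moreover, $a\eta^2u\leq C_\eta:=\sup(6|\dd\eta|^2+2|\eta\Delta\eta|)$ for all real
$\eta\in\Cc(M\setminus\overline U)$.
\end{Lemma}

\begin{proof}
Mollification in the chart gives smooth functions $\nu_n=\tau_n+g_n\geq0$, where
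$\tau_n\to\tau$ in $\WW^{-2,2}$ and $g_n\to g$ in $\LL^1$, all supported in one
compact set $K\subset U$. Let $u_n\geq0$ minimise
\[
\int\big(\tfrac12|\dd u|^2+\tfrac12bu^2+\tfrac a3|u|^3-\nu_nu\big)\,\dd\vol
\]
over $\WW^{1,2}_0(M)$. Then $-\Delta u_n+bu_n+au_n^2=\nu_n$. Testing with
$(u_n-\sup\nu_n)^+$ shows that $u_n$ is bounded. Testing with $\min(u_n/\eps,1)$ and
letting $\eps\to0$ gives $\int(bu_n+au_n^2)\leq\int\nu_n\to\nu(M)$. So $u_n$ and
$\Delta u_n$ are bounded in $\LL^1$, and a subsequence converges a.e.\ to some
$u\geq0$ with $a\|u\|^2\leq\nu(M)$.

For real $\eta\in\Cc(M\setminus K)$, the function $z:=C_\eta/(a\eta^2)$ satisfies
$\Delta z\leq az^2$ on $\{\eta\neq0\}$ and tends to infinity at the boundary of this
set. Testing with $(u_n-z)^+$ gives $u_n\leq z$. This proves the last assertion. It
also shows that the $u_n$ are locally uniformly bounded outside $K$.

Let $y_n$ solve $-\Delta y_n=\tau_n$ in $U$ with $y_n=0$ on $\partial U$. By
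duality with the $\WW^{2,2}$ estimate, $(y_n)$ converges in $\LL^2(U)$. Being
harmonic in $U\setminus K$, it is uniformly bounded near $\partial U$. Hence
$z_n:=u_n-y_n\leq t_0$ near $\partial U$, with $t_0$ independent of $n$. For
$t>t_0$, test $-\Delta z_n+au_n^2\leq g_n$ in $U$ with $\min((z_n-t)^+/\eps,1)$ and
let $\eps\to0$. This gives
\[
a\int_{U\cap\{z_n>t\}}u_n^2\,\dd\vol\leq\int_{U\cap\{z_n>t\}}|g_n|\,\dd\vol .
\]
Since $(z_n)$ is bounded in $\LL^2(U)$ and $(g_n)$ converges in $\LL^1$, the
right-hand side tends to $0$ as $t\to\infty$, uniformly in $n$. On $\{z_n\leq t\}$
we have $u_n\leq t+|y_n|$. So $(u_n^2)$ is uniformly integrable on $U$. By Vitali's
theorem $u_n\to u$ in $\LL^2_{\loc}(M)$, and we can pass to the limit in the
equation.
\end{proof}

\end{document}
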